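\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\indiq}{{\bf 1}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\e}{\epsilon}
\newcommand{\bu}{{\bar u}}
\newcommand{\vip}{\vskip0.2cm}

\newtheorem{theo}{Theorem}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cor}[theo]{Corollary}

\begin{document}

\title[Phase coexistence on the line]{Phase coexistence for a scalar stochastic
heat equation with convection on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We study the equation
$\partial_t u=\partial_{xx}u+\partial_x f(u)+b(u)+\e\sigma(u)\dot W$ on the real
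line, with space-time white noise, Lipschitz coefficients and $\inf\sigma>0$.
It is scalar, local, order-preserving and non-degenerate, so one might expect
it to have at most one invariant distribution. We prove that this is false.
For an explicit class of coefficients and all small $\e$, there are two distinct
invariant distributions, both invariant under translations. No symmetry or
fine tuning is needed: they coexist for a whole interval of external fields.
The proof combines martingale estimates on local $L^1$-norms, a pathwise maximum
principle and an induction on scales.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{The equation}
We are interested in the stochastic heat equation with a convection term
\begin{equation}\label{she}
\partial_t u=\partial_{xx}u+\partial_x[f(u)]+b(u)+\e\,\sigma(u)\dot W,
\qquad t\geq0,\; x\in\rr.
\end{equation}
The unknown $u$ is real-valued, $\e\in[0,1]$, and $W$ is a white noise on
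$[0,\infty)\times\rr$ in the sense of Walsh \cite{w}, with augmented filtration
$(\cF_t)_{t\geq0}$. Throughout the paper,
\begin{equation}\tag{$\cH$}
\hbox{the functions $f,b,\sigma:\rr\to\rr$ are Lipschitz-continuous.}
\end{equation}

On a bounded interval and for $f=0$, Fournier--Printems \cite{fp} used the
martingale dissipation of the $L^1$-norm to show that there is at most one
invariant distribution if $b$ is non-increasing and $(\sigma,b)$ is injective.
In that setting, the monotonicity of $b$ can also be traded for the ellipticity
condition $\inf\sigma>0$, see e.g.\ Peszat--Zabczyk \cite{pz}.

\vip

Does ellipticity force uniqueness on the whole line? This amounts to asking
whether a scalar one-dimensional parabolic equation can have a phase transition.
There are good reasons to think that it cannot. Short-range equilibrium systems
typically have no phase transition in dimension one. Out of equilibrium, Gray \cite{gr}
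proved that homogeneous attractive nearest-neighbor spin systems on $\mathbb Z$
with positive rates are ergodic, and (\ref{she}) is a natural continuous
analogue of these systems. We will nevertheless show that

$\bullet$ equation (\ref{she}) can have two invariant distributions, even with
simple analytic coefficients and $\inf\sigma>0$;

$\bullet$ this coexistence survives the addition of an external field.

\subsection{Solutions}
We write $r^\pm=\max(\pm r,0)$, $G_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$, and
$\|\cdot\|_p$ for the norm of $L^p(\Omega)$. The state space is the Polish space
$\cX$ of continuous functions $v:\rr\to\rr$ for which all the norms
$\sup_x e^{-\lambda|x|}|v(x)|$, $\lambda>0$, are finite. We also set
$|v|_\lambda=\int_\rr|v(x)|e^{-\lambda|x|}dx$.
A {\it rectangle} is a compact set $R=[t_0,t_1]\times[x_0,x_1]$. Its duration is
$t_1-t_0$, its width is $x_1-x_0$, and $\partial R$ is its {\it parabolic}
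boundary, made of the initial side and the two lateral sides.

\begin{defi}
(i) A {\bf mild solution} to (\ref{she}) starting from $u_0\in\cX$ is a continuous
adapted $\cX$-valued process such that for all $t>0$ and $x\in\rr$, a.s.,
\begin{align*}
u(t,x)=G_t*u_0(x)&+\int_0^t[G_{t-s}'*f(u(s))+G_{t-s}*b(u(s))](x)\,ds\\
&+\e\int_0^t\!\!\int_\rr G_{t-s}(x-y)\sigma(u(s,y))W(ds,dy).
\end{align*}

(ii) A {\bf solution in} $R=[t_0,t_1]\times[x_0,x_1]$ is an adapted process,
continuous on $R$, such that for all $\phi\in C^2_c((x_0,x_1))$, on $[t_0,t_1]$,
\begin{equation}\label{weak}
d\int u\phi\,dx=\Big(\int[u\phi''-f(u)\phi'+b(u)\phi]dx\Big)dt
+\e\int\sigma(u)\phi\,W(dt,dx).
\end{equation}
\end{defi}

We take for granted the following two classical consequences of Picard iteration.
See Walsh \cite{w} and Shiga \cite{sh}, and Gy\"ongy \cite{gy} for the flux term,
which only adds a kernel with $L^1$-norm of order $t^{-1/2}$.

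\vip

$\bullet$ For each $u_0\in\cX$ there is a unique mild solution, and this defines
a Markov semigroup $(P_t)_{t\geq0}$ on $\cX$. For all $p,\tau$, the quantity
$\sup_{t\leq\tau,x\in\rr}e^{-\lambda|x|}\|u(t,x)\|_p$ is finite for $\lambda>0$,
and also for $\lambda=0$ if $u_0$ is bounded. Formula (\ref{weak}) holds for
all $\phi$ decaying exponentially together with $\phi'$ and $\phi''$.

\vip

$\bullet$ Given bounded, continuous and adapted data on $\partial R$, there is a
solution in $R$ with these boundary values (subtract their caloric extension and
use the Dirichlet kernel). If the data are deterministic, this solution
is a function of the noise in $R$.

\subsection{Large time behavior}

\begin{defi}
An {\bf invariant distribution} is a probability measure $Q$ on $\cX$ with
$QP_t=Q$ for all $t\geq0$. It is {\bf homogeneous} if it is also invariant
under the translations of $\rr$.
\end{defi}

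We will assume that for some $c_+\ne c_-$, some $\gamma\in(3/4,0.77]$ and some
positive $C_0,\beta,r_0$, the following holds for all $r\in\rr$:
\begin{equation}\tag{$\cC$}
\left\{
\begin{array}{l}
|f(r)-c_+r^++c_-r^-|\leq C_0,\\[2pt]
|b(r)|\leq C_0,\quad\hbox{and}\quad rb(r)\geq\beta|r|\ \hbox{ if }|r|\geq r_0,\\[2pt]
C_0^{-1}(1+|r|)^\gamma\leq\sigma(r)\leq C_0(1+|r|)^{0.77}.
\end{array}\right.
\end{equation}
Thus large positive and large negative values travel at different speeds,
the drift is bounded and pushes them away from $0$, and the noise is
non-degenerate and grows a little faster than $|r|^{3/4}$.

\begin{theo}\label{main}
Assume $(\cH)$ and $(\cC)$, and fix $r_1>0$ and $\eta>0$. There is $\e_0>0$,
depending only on $r_1$, $\eta$ and the constants in $(\cH)$ and $(\cC)$, such that
for all $\e\in(0,\e_0]$, equation (\ref{she}) has homogeneous invariant
distributions $Q_+$ and $Q_-$ with the following properties.

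(i) There holds
$$
\int(r_1-v(0))^+Q_+(dv)\leq\eta,\qquad\int(r_1+v(0))^+Q_-(dv)\leq\eta.
$$
In particular, $Q_+\ne Q_-$ as soon as $\eta<r_1/2$.

(ii) The moment $\int|v(0)|^\theta Q_\pm(dv)$ is finite for
$0<\theta<(4\gamma-3)/3$ and infinite for $\theta=1$.
\end{theo}

Asymptotic confluence fails as well. If $u$ and $v$ are driven by the same noise
and start with laws $Q_+$ and $Q_-$, then
$P[u(t,x)-v(t,x)\geq2r_1-2]\geq1-2\eta$ for all $t$ and $x$.

\vip

As far as we know, Theorem \ref{main} gives the first scalar, local,
one-dimensional parabolic equation with non-degenerate white noise that has
several homogeneous invariant distributions. Here are the closest results we
are aware of.

\vip

$\bullet$ On the line and for $f=0$, Shang--Zhai--Zhang \cite{szz} prove
uniqueness and exponential mixing when $(b(r)-b(z))(r-z)\leq-\alpha(r-z)^2$ with
$\alpha>0$. They also point out that the strong Feller property is lost on $\rr$.

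\vip

$\bullet$ For gradient equations with additive noise, Funaki \cite{fu} and
Bignamini--De Vecchi--Villanueva Mariz \cite{bdv} identify reversible measures
with Gibbs measures. It is shown in \cite{bdv} that the reversible measure is unique for the
Laplacian, and that uniqueness can fail for long-range nonlocal operators.

\vip

$\bullet$ Several invariant distributions are known to occur when the noise is
degenerate. In Mueller--Tribe \cite{mt} and Khoshnevisan--Kim--Mueller--Shiu
\cite{kkms}, $\sigma(0)=0$ and $0$ is an absorbing state. In
Dunlap--Graham--Ryzhik \cite{dgr}, the noise is a gradient and the spatial mean
is conserved.

\vip

$\bullet$ G\'acs \cite{ga} built a non-ergodic one-dimensional cellular automaton
with positive rates. It has a huge alphabet and is programmed to run a hierarchy
of error corrections. We share with this work the principle that errors have to
be repaired at every scale. Here the repairing structures are produced by the
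noise itself.

\vip

{\it Example 1.} For $h\in(-1,1)$, consider
$$
\partial_tu=\partial_{xx}u+\partial_x\sqrt{1+u^2}+\tanh u+h+\e(1+u^2)^{0.38}\dot W.
$$
For $h=0$, this equation is invariant under $u(t,x)\mapsto-u(t,-x)$, and
Theorem \ref{main} shows that this symmetry is spontaneously broken for small $\e$.

\vip

{\it Example 2.} Fix $h_0\in(0,1)$ in the same equation. The constants in
$(\cH)$ and $(\cC)$ are uniform in $|h|\leq h_0$. For $\e$ small, the two phases
thus coexist for {\it all} $h\in[-h_0,h_0]$. The ferromagnetic Ising
model does not behave in this way in any dimension.

\subsection{The mechanism}
This subsection is only heuristic. Where $u$ is large and positive, the drift
injects mass at a constant rate, and the mass of a bump then evolves roughly as a
martingale. A bump of height $h$ has width $h^{2-2\gamma}$ and lifetime
$h^{4-4\gamma}$, compare with the moment bounds of Chen--Xia \cite{cx}. A unit of
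mass grows into such a bump with probability $h^{2\gamma-3}$, so these bumps cover
a fraction $h^{3-4\gamma}$ of the line. For $\gamma>3/4$ we thus expect a
stationary state with rare bumps of all sizes.

Now let the noise create a negative droplet. Since $c_+\ne c_-$, it moves
ballistically with respect to the bumps. Before it has had time to gather much
mass, it meets a much heavier bump and is erased. The same holds with the signs
exchanged, so each phase is protected against the other.

Power laws due to injection appear in the aggregation model of Takayasu \cite{ta},
and Dunlap--Mukherjee \cite{dm} found heavy-tailed stationary solutions for
linear multiplicative noise. Two species moving in opposite directions also cause
the symmetry breaking in the bridge model of Evans--Foster--Godr\`eche--Mukamel
\cite{efgm}. We use no result from these works.

\subsection{Plan of the paper}
Section \ref{smax} contains a pathwise maximum principle. In Section \ref{sone} we
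use it to study a single bump. The core of the paper is Section \ref{sind}, where we
show that bumps at one scale allow new bumps to grow, and pass to the next scale.
Theorem \ref{main} is proved in Section \ref{sinv}. Section \ref{sopen} lists what
remains open, and two standard estimates are gathered in an appendix.

\section{A pathwise maximum principle}\label{smax}

It is enough to build $Q_+$, since $-u$ solves an equation of the same type.
Let $c=c_--c_+$ and $a=\max(r_0,r_1)$. The process
$a^{-1}u(t/c^2,x/c-c_+t/c^2)$ solves an equation of the form (\ref{she}), with
another white noise and with flux $r\mapsto(f(ar)-c_+ar)/(ca)$.
Homogeneous invariant distributions of the two equations correspond to each other.
We may and will therefore assume that
$$
c_+=0,\qquad c_-=1,\qquad r_0=1,
$$
and it suffices to treat $r_1=2$. In this frame positive values are at rest and
negative values move to the left at speed $1$. The letter $C$ denotes constants
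that depend only on those of $(\cH)$ and $(\cC)$, unless otherwise stated. We have
\begin{equation}\label{fb}
|f(r)+r^-|\leq C,\qquad |b(r)|\leq C,\qquad b(r)\geq\beta-C[(2-r)^+\land1].
\end{equation}

Let $c\in\{0,1\}$. A smooth function $\Psi$ is {\it $c$-caloric} if
$\partial_t\Psi=\partial_{xx}\Psi+c\partial_x\Psi$. Given predictable processes
$F,B,S$ on $[t_0,\infty)\times\rr$ with bounded moments of all orders, we call
{\it $c$-potential} of $(F,B,S)$ the continuous version of
\begin{align*}
Z(t,x)=&\int_{t_0}^t[G'_{t-s}*F(s)+G_{t-s}*B(s)](x+c(t-s))\,ds\\
&+\int_{t_0}^t\!\int_\rr G_{t-s}(x+c(t-s)-y)S(s,y)W(ds,dy).
\end{align*}
It solves $\partial_tZ=\partial_{xx}Z+c\partial_xZ+\partial_xF+B+S\dot W$ in the
weak sense, with $Z(t_0)=0$.

Subtracting a stochastic convolution in order to use the maximum principle is a
classical device, see e.g.\ Nualart--Pardoux \cite{np}. We need a version in which
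only the noise acting on $\{w>0\}$ is subtracted.

\begin{pro}\label{mp}
Let $R$ be a rectangle or a strip $[t_0,t_1]\times\rr$, and let $w$ be a continuous
adapted process on $R$ solving, in the weak sense,
$$
\partial_tw=\partial_{xx}w+c\partial_xw+\partial_xF+B-\chi+S\dot W,
$$
where $F,B,S,\chi$ are predictable, a.s.\ locally bounded, and $\chi\geq0$.
Let $\cO\subset R$ be a predictable random set such that $(F,B,S)\indiq_\cO$ has
bounded moments of all orders, and let $Z$ be the $c$-potential of
$(F,B,S)\indiq_\cO$. Then a.s., for every rectangle $R'\subset R$ with
$R'\cap\{w>0\}\subset\cO$ and all nonnegative $c$-caloric functions $\Psi,\Gamma$,
$$
w\leq\Psi\hbox{ on }\partial R'\quad\hbox{and}\quad|Z|\leq\Gamma\hbox{ on }R'
\qquad\Longrightarrow\qquad w\leq\Psi+2\Gamma\hbox{ on }R'.
$$
\end{pro}

\begin{proof}
Let $J\times I\subset R$ be an open rectangle with rational corners, and let $\phi$
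belong to a countable dense subset of $C^2_c(I)$. On the event
$\{J\times I\subset\cO\}$, the bracket of the local martingale
$\int\!\int S\indiq_{\cO^c}\phi\,dW$ is constant on $J$. Hence so is the local
martingale itself, see Revuz--Yor \cite[Proposition IV.1.13]{ry}. Therefore a.s.,
$$
(\partial_t-\partial_{xx}-c\partial_x)(w-Z)=-\chi\leq0
$$
in the sense of distributions in the interior of $\cO$.

The continuous function $v=w-Z-\Psi-\Gamma$ is nonpositive on $\partial R'$, and
$\{v>0\}\subset\{w>0\}$ in $R'$. So $v$ is a subsolution near each interior point
of $R'$ where it is positive, and this implies $v\leq0$. Indeed, otherwise
$v-\alpha(t-t_0)$ would have a positive maximum over a slightly shorter rectangle,
for some $\alpha>0$. A mollified version would have a nearby maximum
point, at which $\partial_tv\geq\alpha$, $\partial_xv=0$ and $\partial_{xx}v\leq0$.
This is impossible.
\end{proof}

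A first consequence is a local version of the comparison theorem of
Donati-Martin and Pardoux \cite{dp}.

\begin{cor}\label{comp}
Let $u,v$ be two solutions in a rectangle $R$. Then a.s., if $v\leq u$ on
$\partial R$, then $v\leq u$ on $R$. This remains true if the equation for $v$
contains an additional bounded drift $-\chi\leq0$.
\end{cor}

\begin{proof}
Set $w=v-u$. Let $\vartheta$ be the infimum of the times at which $w>0$ at some
point of $\partial R$ or $w\geq1$ at some point of $R$, with $\inf\emptyset=t_1$.
Let $\cO=\{w>0,\ t_0<t\leq\vartheta\}$, and let $Y_t\leq1$ be the supremum of
$w\indiq_\cO$ up to time $t$. We use Proposition \ref{mp} with $c=0$, $\Psi=0$ and
$\Gamma$ constant. It shows that $Y_t\leq2\sup|Z|$, the supremum being over the
part of $R$ up to time $t$. By $(\cH)$, $|F|+|B|+|S|\leq Cw$ on $\cO$.

Assume that $Y_s=0$ a.s. Cover the width of $R$ by $O(\tau^{-1/2})$ intervals of
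length $\sqrt\tau$. Lemma \ref{pot} then gives, for $\tau\leq1$ and $p>8$,
$$
\|Y_{s+\tau}\|_p\leq C_{p,R}\,\tau^{1/4-1/(2p)}\|Y_{s+\tau}\|_p.
$$
So $Y_{s+\tau}=0$ a.s.\ for some $\tau>0$ independent of $s$, and thus $Y\equiv0$.
When $v\leq u$ on $\partial R$, this forces $\vartheta=t_1$ and $w\leq0$.
\end{proof}

\section{Estimates at a given scale}\label{sone}

From now on $L$ is the $200$-th power of a large integer, and
\begin{gather*}
\Theta=L^{1.01},\qquad \rho=\sqrt\Theta,\qquad T=L^{1.7},\qquad N=T/\Theta=L^{0.69},\\
K=L^{1.1},\qquad m=L^{1.69},\qquad H=L^{1.85},\qquad\Lambda=L^{200}.
\end{gather*}
All these numbers are integers. Our bumps will have height $m$, width of order
$\rho$ and spacing $L$. They take time $T$ to grow and are used during time
$2\Theta$. The levels $-K$ and $H$ will bound the solution up to constant
factors, and $-\Lambda$ is a crude {\it a priori} bound.

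An assertion holds {\it with overwhelming probability} (w.o.p.) if for every $p$
it fails with probability at most $C_pL^{-p}$. Here $C_p$ depends only on $p$ and
on the constants in $(\cH)$ and $(\cC)$. It depends neither on $\e\in[0,1]$ nor on
the solution considered. Many of our assertions are implications: the claim is
then that the premise holds and the conclusion fails with probability at most
$C_pL^{-p}$, and no conditioning is involved. We freely use polynomially many
translates of such assertions at the same time.

By Lemma \ref{pot} and the Markov inequality, if $|F|,|B|,|S|$ are bounded by
constants $\bar F,\bar B,\bar S$, and if $R$ has duration $\tau\in[1,2T]$ and
width at most $L^3$, then the potential started at the initial time of $R$ satisfies
\begin{equation}\label{zb}
\sup_R|Z|\leq L^{0.0001}(\bar F\tau^{1/2}+\bar B\tau+\bar S\tau^{1/4})
\quad\hbox{w.o.p.}
\end{equation}

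Let $u$ be a solution in such a rectangle. Proposition \ref{mp} applies to $w=u$
with $c=0$ and $F=f(u)$, and to $w=-u$ with $c=1$ and $F=u-f(u)$. In both cases
$|F|+|B|\leq C$ on $\{w>0\}$, by (\ref{fb}). Let $Z_D^\pm$ be the potential
corresponding to $w=\pm u$ and $\cO=\{0<\pm u\leq D\}$. Assume that
\begin{equation}\label{dt}
(D\geq K\hbox{ and }\tau\leq2\Theta)\quad\hbox{or}\quad(D\geq H\hbox{ and }\tau\leq2T).
\end{equation}
Since $K^{0.77}\Theta^{1/4}=L^{1.0995}$ and $H^{0.77}T^{1/4}=L^{1.8495}$, we have
$\tau+D^{0.77}\tau^{1/4}\leq CDL^{-0.0005}$. Thus (\ref{zb}) gives
\begin{equation}\label{zd}
\sup_R|Z^\pm_D|\leq D/100\quad\hbox{w.o.p.}
\end{equation}

\begin{lem}\label{bounds}
Let $u$ be a solution in $R=[0,\tau]\times[x_0,x_1]$, with $\tau\geq1$ and
$x_1-x_0\leq L^3$. Each of the following implications holds w.o.p.

(i) Assume (\ref{dt}) and fix a sign. If $\pm u\leq D$ on $\partial R$, then
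$\pm u\leq2D$ on $R$.

(ii) Assume $\tau=2\Theta$. If $u\geq-\Lambda$ on $R$ and $u(0,\cdot)\geq-K$, then
$u\geq-2K$ on $[0,2\Theta]\times[x_0+L,x_1-L^{3/2}]$.

(iii) Assume $\tau=\Theta$ and $x_1-x_0\leq10L$. If $u\geq-\Lambda$ on $R$ and
$u(\cdot,x_1)\geq0$, then $u(\Theta,\cdot)\geq-K$ on $[x_0+L,x_1]$.
\end{lem}

\begin{proof}
For (i), suppose that $\pm u$ reaches $2D$, and stop $R$ at the first time it does.
Proposition \ref{mp}, with $\Psi=D$ and (\ref{zd}) for $Z^\pm_{2D}$, gives
$\pm u\leq D+4D/100$ on the stopped rectangle, a contradiction.

\vip

For (ii) and (iii), we use (\ref{zd}) for the $O(\log L)$ values
$D=2^iK\leq2\Lambda$, and we halve the lower bound repeatedly.

In case (ii), let $D\geq4K$ and suppose that $u\geq-D$ on
$[0,2\Theta]\times[y_0,y_1]$. The function $\Psi=K+De^{y_0-x}+De^{x-y_1+2t}$ is
$1$-caloric and dominates $-u$ on the parabolic boundary of this rectangle. Hence
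$$
-u\leq K+2e^{-5}D+D/50\leq D/2\quad\hbox{on }[0,2\Theta]\times[y_0+5,y_1-4\Theta-5].
$$
After $O(\log L)$ steps we get $u\geq-2K$. We have lost $O(\log L)\leq L$ on the
left and $O(\Theta\log L)\leq L^{3/2}$ on the right.

In case (iii), let $D\geq2K$ and suppose that $u\geq-D$ on
$[s,\Theta]\times[y_0,x_1]$. We now use the $1$-caloric function
$\Psi=De^{y_0-x}+De^{(x_1-x)/2-(t-s)/4}$ and get
$$
-u\leq(e^{-5}+e^{-5L/2}+1/50)D\leq D/2\quad\hbox{on }[s+30L,\Theta]\times[y_0+5,x_1].
$$
After $O(\log L)$ steps we get $u\geq-K$, and the time spent is
$O(L\log L)<\Theta$.
\end{proof}

Next, on time scale $\Theta$, bumps of height $m$ hardly feel the noise or the
negative values.

\begin{lem}\label{heat}
Let $u$ be a solution in $R=[0,\tau]\times[-L^{0.8},L^{0.8}]$, with
$1\leq\tau\leq2\Theta$. W.o.p., if $-4K\leq u\leq2H$ on $R$, then for all
$t\in(0,\tau]$ and $|x|\leq2\rho$,
$$
u(t,x)\geq\int_{-\rho}^\rho G_t(x-y)u^+(0,y)dy-L^{1.68}.
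$$
\end{lem}

\begin{proof}
Extend $u(0,\cdot)$ continuously by constants, and set $w(t)=G_t*u(0)-u(t)$.
We apply Proposition \ref{mp} with $c=0$ and $\cO=\{-4K\leq u\leq2H\}$. By
(\ref{zb}), w.o.p.,
$$
\sup_R|Z|\leq CL^{0.0001}(K\Theta^{1/2}+\Theta+H^{0.77}\Theta^{1/4})\leq L^{1.678},
$$
because $K\Theta^{1/2}=L^{1.605}$ and $H^{0.77}\Theta^{1/4}=L^{1.677}$.
Under the premise, $w(0)=0$ and $w\leq3H$. We may thus take
$\Psi=3He^{t/\Theta}\cosh(x/\rho)/\cosh(L^{0.8}/\rho)$, which is at most $1$ for
$|x|\leq2\rho$. It only remains to note that
$G_t*u(0)(x)\geq\int_{-\rho}^\rho G_t(x-y)u^+(0,y)dy-4K$.
\end{proof}

We now introduce the {\it reference solution} $U$ at scale $L$. This is the solution
in
$$
R_L=[0,2\Theta]\times[-3L,L]
$$
which equals $-2K$ on the lateral sides, and whose initial value equals $m$ on
$[-\rho,\rho]$, equals $-2K$ outside $(-2\rho,2\rho)$, and is affine in between.

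\begin{cor}\label{ref}
W.o.p., the reference solution satisfies

(a) $-4K\leq U\leq2m$ on $R_L$;

(b) $U\geq m/4$ on $[0,2\Theta]\times[-\rho,\rho]$;

(c) $U(\Theta,\cdot)\geq-K$ on $[-2L,0]$.
\end{cor}

\begin{proof}
Lemma \ref{bounds}-(i) gives (a). For $|x|\leq\rho$ and $t\leq2\Theta$, we have
$\int_{-\rho}^\rho G_t(x-y)dy\geq\int_0^{2\rho}G_{2\Theta}(y)dy>1/3$, so (b) follows
from Lemma \ref{heat}. Then Lemma \ref{bounds}-(iii) on $[0,\Theta]\times[-3L,0]$
gives (c).
\end{proof}

The quantity that we will follow from scale to scale measures how well a bump
restores positivity on its left:
$$
\delta_L=\sup\big\{\E[(2-U(t,x))^+\land5K]\;:\;t\in[\Theta,2\Theta],\ x\in[-2L,0]\big\}.
$$
The smallness of $\e$ is used only through the next lemma, and only at one scale.

\begin{lem}\label{base}
For $L$ large enough, $\delta_L\leq C_L\e$, where $C_L$ depends only on $L$ and on
the constants in $(\cH)$ and $(\cC)$.
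\end{lem}

\begin{proof}
Let $U^0$ be the reference solution for $\e=0$. The mild formulation and the
Gronwall Lemma give $\sup_{R_L}\|U-U^0\|_2\leq C_L\e$. So we have to show that
$U^0\geq2$ on $[\Theta,2\Theta]\times[-2L,0]$. Being deterministic, $U^0$ satisfies
(a) and (b) for large $L$.

Let $C_1\geq1$ be a bound for $|b(r)|$ and $|f(r)+r^-|$, and let
$q(r)=5C_1+\min(r,1)/2$. Let $\varphi$ solve $\varphi'=q(\varphi)-f(\varphi)$ on
$\rr$, with $\varphi(0)=0$. Then $\varphi'\geq4C_1+\varphi^-/2$ everywhere, and
$\varphi'\leq7C_1$ on $[0,\infty)$. In particular $\varphi(x)\to-\infty$
exponentially fast as $x\to-\infty$. With $\nu=\min(1/4,\beta/(7C_1))$, we have a.e.
$$
\varphi''+(f(\varphi))'+b(\varphi)=\tfrac12\varphi'\indiq_{\{\varphi<1\}}+b(\varphi)
\geq\nu\varphi'.
$$
Hence $v(t,x)=\varphi(x+\min(\nu t-L/2,5L/2))$ is a subsolution on
$[0,2\Theta]\times[-3L,0]$. On the initial and left sides,
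$v\leq\varphi(-L/2)\leq-4K$. On the right side, $v\leq18C_1L\leq m/4$. Corollary
\ref{comp} yields $U^0\geq v$. Finally, $v(t,x)\geq\varphi(L/2)\geq2$ for
$t\geq\Theta\geq3L/\nu$ and $x\geq-2L$.
\end{proof}

\section{From one scale to the next}\label{sind}

We cut the line into cells $I_j=[jL,(j+1)L]$. Let $u$ be a solution, defined on a
rectangle that contains all the sets considered below.

\begin{defi}
A pair of integers $(k,j)$ is {\bf good} if $u(k\Theta,\cdot)\geq-K$ on
$[(j-4)L,(j+1)L]$ and if there is a {\bf bump} in $I_j$ at time $k\Theta$, that is
an integer $y$ such that $[y-2\rho,y+2\rho]\subset I_j$ and $u(k\Theta,\cdot)\geq m$
on $[y-2\rho,y+2\rho]$. The pair $(k,j)$ is {\bf sheltered} if
$(k,j+1),\dots,(k,j+L-1)$ are all good.
\end{defi}

Let $y_{k,j}$ be the leftmost bump in $I_{j+1}$ at time $k\Theta$, or
$(j+1)L+2\rho$ if there is none. It is $\cF_{k\Theta}$-measurable and takes at most
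$L$ values. For each of these values $y$, consider the solution in
$R_L+(k\Theta,y)$ whose boundary data are the translated data of $U$. We call
$U^{k,j}$ the one corresponding to $y=y_{k,j}$. By a union bound over $y$, it
satisfies the translated form of Corollary \ref{ref} w.o.p. Observe that
$I_j\subset[y_{k,j}-2L,y_{k,j}-2\rho]$. Since the noise after time $k\Theta$ is
independent of $\cF_{k\Theta}$,
\begin{equation}\label{cond}
\E\big[(2-U^{k,j}(t,x))^+\land5K\,\big|\,\cF_{k\Theta}\big]\leq\delta_L
\quad\hbox{for }t\in[(k+1)\Theta,(k+2)\Theta],\ x\in I_j.
\end{equation}

\begin{lem}\label{dom}
W.o.p., if $(k,j)$ is sheltered and $u\geq-\Lambda$ on
$[k\Theta,(k+2)\Theta]\times[(j-3)L,(j+L)L]$, then $u\geq-2K$ on
$[k\Theta,(k+2)\Theta]\times[(j-2)L,(j+3)L]$, and $u\geq U^{k,j}$ on the rectangle
of $U^{k,j}$.
\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{bounds}-(ii). Together with the bump at
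$y_{k,j}$, it shows that $u\geq U^{k,j}$ on the parabolic boundary of
$R_L+(k\Theta,y_{k,j})$. We conclude with Corollary \ref{comp}.
\end{proof}

The following result is the key step: a cell that is sheltered for a long time
grows its own bump. The assumption on $\delta_L$ is only a fixed smallness
condition, whereas the conclusion holds with overwhelming probability.

\begin{pro}\label{regen}
There is $\delta_*>0$, depending only on the constants in $(\cH)$ and $(\cC)$, such
that the following holds whenever $\delta_L\leq\delta_*$. Let $u$ be a solution in
$R=[0,(N+2)\Theta]\times[-5L,L^2]$. W.o.p., if $u\geq-\Lambda$ on $R$ and if $(k,0)$
is sheltered for $k=0,\dots,N$, then $(N+2,0)$ is good.
\end{pro}

\begin{proof}
Write $U^k=U^{k,0}$. All the processes below are defined on the whole probability
space. Inequalities between them are claimed under the premise, outside an event
whose complement holds w.o.p. In particular we use Lemma \ref{dom} and Corollary
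\ref{ref} for $k=0,\dots,N$.

\vip

{\it Step 1: the lower bound $-K$.} We have $u\geq U^N\geq0$ on the line
$x=y_{N,0}$ during $[(N+1)\Theta,(N+2)\Theta]$. Lemma \ref{bounds}-(iii), applied
for each possible value of $x_1=y_{N,0}$ with $x_0=-5L$, gives
$u((N+2)\Theta,\cdot)\geq-K$ on $[-4L,L]$. It remains to find a bump in $I_0$.

\vip

{\it Step 2: truncation.} Let $\bu$ be the solution in
$\bar R=[\Theta,(N+2)\Theta]\times I_0$ with data $\max(-2K,\min(u,2m))$ on
$\partial\bar R$. By Lemma \ref{dom}, these data equal $\min(u,2m)$. Thus $\bu\leq u$
by Corollary \ref{comp}, and $\bu\leq2H$ by Lemma \ref{bounds}-(i). We claim that
\begin{equation}\label{low}
\bu\geq U^k\quad\hbox{on }\bar R\cap\{k\Theta\leq t\leq(k+2)\Theta\},\qquad k=0,\dots,N.
\end{equation}
Indeed $U^k\leq\min(u,2m)$, so the inequality holds on $\partial\bar R$. For $k=0$
this is enough to apply Corollary \ref{comp}. For $k\geq1$ we also need it at time
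$k\Theta$. But by induction and Corollary \ref{ref}-(c), on $I_0$,
$$
\bu(k\Theta,\cdot)\geq U^{k-1}(k\Theta,\cdot)\geq-K\geq-2K=U^k(k\Theta,\cdot).
$$
This proves (\ref{low}). In particular $-4K\leq\bu\leq2H$ on $\bar R$.

\vip

{\it Step 3: low values are rare.} For $x\in I_0$, $0\leq k<N$ and
$t\in[(k+1)\Theta,(k+2)\Theta)$, set $V(t,x)=(2-U^k(t,x))^+\land5K$. By (\ref{low})
and Corollary \ref{ref}-(a), $(2-\bu)^+\leq V$. The variable
$$
\xi_k=\frac1{L\Theta}\int_{(k+1)\Theta}^{(k+2)\Theta}\!\int_0^L(V\land1+V/L)\,dxdt
$$
is $\cF_{(k+2)\Theta}$-measurable and takes values in $[0,6L^{0.1}]$. By (\ref{cond}),
$\E[\xi_k|\cF_{k\Theta}]\leq2\delta_*$. We apply the Azuma--Hoeffding inequality
separately to even and odd $k$. It shows that $\sum_{k<N}\xi_k\leq3\delta_*N$, except
with probability $2\exp(-\delta_*^2L^{0.49}/C)$. Setting
$J=[\Theta,\Theta+T]$, we thus have w.o.p.
\begin{equation}\label{rare}
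\int_J\int_0^L(V\land1+V/L)\,dxdt\leq3\delta_*LT.
\end{equation}

{\it Step 4: growth of the mass.} Let $\phi(x)=\sin^2(\pi x/L)$ and
$$
X_t=\int_0^L(\bu(t,x)+5K)\phi(x)dx.
$$
Then $X_t\geq0$ and $X_\Theta\leq LT$. Since $\phi$ and $\phi'$ vanish at $0$ and $L$,
(\ref{weak}) holds for $\phi$ by approximation. Write it as $dX_t=g_tdt+dM_t$, with
$M_\Theta=0$. We have $\int\phi=L/2$, $|\phi'|\leq C/L$ and
$\int|\bu\phi''|\leq CH/L=CL^{0.85}$. So (\ref{fb}) gives
$$
g_t\geq\beta L/2-CL^{0.85}-C_2\int_0^L(V\land1+V/L)\,dx,
\qquad|g_t|\leq CL+C\int_0^L(V/L)\,dx,
$$
where $C_2$ depends only on the constants in $(\cC)$. We fix
$\delta_*=\beta/(24C_2)$. By (\ref{rare}),
\begin{equation}\label{drift}
\int_Jg_tdt\geq\beta LT/3,\qquad\int_J|g_t|dt\leq CLT.
\end{equation}

For $r\in[-4K,2H]$, there holds
$\sigma(r)^2\leq C(1+|r|)^{1.54}\leq CH^{0.54}(r+5K)$. As $H^{0.54}=L^{0.999}$,
\begin{equation}\label{brack}
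d\langle M\rangle_t\leq CL^{0.999}X_t\,dt.
\end{equation}
By the exponential inequality for continuous local martingales, w.o.p.,
$|M_t|<\beta LT/12$ for all $t$ such that $\langle M\rangle_t\leq L^{-0.0005}(LT)^2$.
Suppose that $|M|$ reaches $\beta LT/12$ for the first time at $t\in J$. Then
$X\leq CLT$ on $[\Theta,t]$ by (\ref{drift}), whence
$\langle M\rangle_t\leq CL^{-0.001}(LT)^2$ by (\ref{brack}). This is a contradiction.
Using (\ref{drift}) again, we conclude that
$$
X_{(N+1)\Theta}\geq\beta LT/4.
$$

{\it Step 5: the bump.} Set $s=(N+1)\Theta$. Both $KL=L^{2.1}$ and $HL^{0.8}=L^{2.65}$
are negligible compared with $LT=L^{2.7}$. Step 4 therefore implies that
$$
\int_{L^{0.8}}^{L-L^{0.8}}\bu^+(s,x)dx\geq\beta LT/5.
$$
Hence there is a multiple $y$ of $\rho$ in $[L^{0.8},L-L^{0.8}]$ such that
$\int_{y-\rho}^{y+\rho}\bu^+(s,x)dx\geq\beta\rho T/5$. We apply Lemma \ref{heat} to
$\bu$ on $[s,s+\Theta]\times[y-L^{0.8},y+L^{0.8}]$, for all possible $y$. Since
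$G_\Theta\geq1/(C\rho)$ on $[-3\rho,3\rho]$, we obtain for $|x-y|\leq2\rho$
$$
u((N+2)\Theta,x)\geq\bu((N+2)\Theta,x)\geq T/C-L^{1.68}\geq m.
$$
Thus $y$ is a bump in $I_0$ at time $(N+2)\Theta$.
\end{proof}

A bump at scale $L^{100}$ lives long enough to start a chain of bumps at scale $L$,
which fills the region on its left. This gives the induction step.

\begin{pro}\label{step}
If $L$ is large enough and $\delta_L\leq\delta_*$, then
$\delta_{L^{100}}\leq\delta_L+1/L$.
\end{pro}

\begin{proof}
Primes refer to the scale $L'=L^{100}$. We apply the results of this section, at
scale $L$, to $u=U'$. All that follows holds w.o.p. By Corollary \ref{ref},
$u\geq-4K'\geq-\Lambda$ on $R_{L'}$, and $u\geq m'/4\geq m$ on
$[0,2\Theta']\times[-\rho',\rho']$. So $(k,j)$ is good for all $0\leq j<L$ and
$0\leq k\Theta\leq2\Theta'$.

By Proposition \ref{regen} and induction on $i=1,\dots,2L'/L$, the pair $(k,-i)$ is
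good as soon as $i(N+2)\Theta\leq k\Theta\leq2\Theta'$. This uses polynomially many
translates of the proposition, all in rectangles contained in $R_{L'}$. Since
$$
(2L'/L)(N+2)\Theta\leq4L^{100.7}\leq L^{101}-\Theta=\Theta'-\Theta,
$$
the pair $(k,j)$ is sheltered whenever $-2L'/L\leq j<0$ and
$\Theta'-\Theta\leq k\Theta\leq2\Theta'$.

Fix now $t\in[\Theta',2\Theta']$ and $x\in[-2L',0]$. Choose such a pair with
$x\in I_j$ and $(k+1)\Theta\leq t\leq(k+2)\Theta\leq2\Theta'$. By Lemma \ref{dom},
w.o.p., $U'(t,x)\geq U^{k,j}(t,x)\geq-4K$. Using (\ref{cond}), we get
$$
\E[(2-U'(t,x))^+\land5K']\leq\delta_L+5K'C_pL^{-p}.
$$
As $K'=L^{110}$, it suffices to take $p=112$.
\end{proof}

\section{The invariant distributions}\label{sinv}

In this section, $u$ is the mild solution on the line starting from a constant
$A\geq1$. Its law is invariant under translations. We will average it over the time
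interval $[0,A]$ and let $A\to\infty$. We begin with crude bounds. Recall that
$c_+=0$ and $c_-=1$, and note that $A^+=A$ and $A^-=0$.

\begin{lem}\label{line}
For $p>8$, $\tau\geq1$ and $x_0\in\rr$,
$$
\big\|\sup\{u^\pm(t,x):t\leq\tau,\ |x+c_\pm t-x_0|\leq1\}\big\|_p\leq C_p(A^\pm+\tau^2).
$$
\end{lem}

\begin{proof}
We may take $x_0=0$. Set $\Sigma=1+\sup_{t\leq\tau,x}\|u^\pm(t,x)\|_p<\infty$. We use
Proposition \ref{mp} on $[0,\tau]\times\rr$, with $w=\pm u$, $c=c_\pm$ and
$\cO=\{w>0\}$. The function $\Gamma_0=e^{t/\tau}\cosh((x+ct)/\sqrt\tau)$ is
$c$-caloric. Let $\zeta=\sup|Z|/\Gamma_0$. Summing the bound of Lemma \ref{pot} over
intervals of length $\sqrt\tau$, we find
$\|\zeta\|_p\leq C_p(\tau+\Sigma^{0.77}\tau^{1/4})$.

As $u$ is continuous with values in $\cX$, we have $w\leq A^\pm+\Gamma_0$ on the
parabolic boundary of $[0,\tau]\times[-n,n]$ for all large $n$. Hence
$u^\pm\leq A^\pm+(1+2\zeta)\Gamma_0$. The norm in the statement is thus at most
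$A^\pm+C_p(\tau+\Sigma^{0.77}\tau^{1/4})$. By translation invariance, it is also at
least $\Sigma-1$. The Young inequality gives $\Sigma\leq C_p(A^\pm+\tau^2)$, and the
result follows.
\end{proof}

\begin{pro}\label{flat}
If $L$ is large enough, $\delta_L\leq\delta_*$ and $A=L^{17}$, then
$$
\sup_{t\leq A}\E[(2-u(t,0))^+]\leq\delta_L+1/L.
$$
\end{pro}

\begin{proof}
By Lemma \ref{line}, w.o.p., for all $|x|\leq L^{20}$, we have
$u(t,x)\geq-L^{35}\geq-\Lambda$ for $t\leq A$ and $-L^5\leq u(t,x)\leq L^{18}$ for
$t\leq L^2$. We may thus apply translates of Lemma \ref{heat}, at scale $L^{10}$ and
with $\tau=L^2$. This gives, w.o.p.,
$$
u\geq A/3-L^{16.8}\geq m\quad\hbox{on }[0,L^2]\times[-L^{19},L^{19}].
$$
We deduce that w.o.p., $(k,j)$ is good whenever $0\leq k\Theta\leq A$ and
$0\leq j\leq L^{17}-kL$. For $k\leq N+1$, this follows from the last display. For
larger $k$, it follows from Proposition \ref{regen} by induction. Since
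$A/\Theta=L^{15.99}$, all the pairs $(k,0)$ with $0\leq k\Theta\leq A$ are sheltered.

If $t\leq\Theta$, then $u(t,0)\geq2$ w.o.p. Otherwise, choose $k\geq0$ with
$(k+1)\Theta\leq t\leq(k+2)\Theta\leq A$. Then $u(t,0)\geq U^{k,0}(t,0)\geq-4K$ w.o.p.\
by Lemma \ref{dom}, and we use (\ref{cond}). In both cases the exceptional event
contributes at most $1/L$, by the Cauchy--Schwarz inequality and Lemma \ref{line}.
\end{proof}

So far, we have not used the lower bound on $\sigma$. We now show that it keeps the
solution from escaping to $+\infty$. As in Fournier--Printems \cite{fp}, the point is
that an almost nonnegative martingale cannot have a large bracket. The idea of bounding
this bracket from below by a power of the mass also appears in extinction proofs,
see Mueller--Perkins \cite{mp}.

\begin{pro}\label{tight}
Let $\e>0$, assume that $\sup_{t\leq A}\E[u^-(t,0)]\leq1$, and set
$\mu=A^{-1}\int_0^A\cL(u(t))dt$. For all $\ell\geq1$,
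$$
\mu\big(|v|_{1/\ell}>2\ell^3\big)\leq C_\e\,\ell^{3-4\gamma},
$$
where $C_\e$ does not depend on $A$ or $\ell$.
\end{pro}

\begin{proof}
Let $\kappa_\ell(x)=1/(\ell\cosh(x/\ell))$. It satisfies $\int\kappa_\ell=\pi$,
$|\kappa_\ell'|\leq\kappa_\ell/\ell$ and $|\kappa_\ell''|\leq\kappa_\ell/\ell^2$. Set
$Y_\ell(v)=\int v^+\kappa_\ell$ and $\tilde Y_\ell(v)=\int v^-\kappa_\ell$. Then
$\E[\tilde Y_\ell(u(t))]\leq\pi$ for $t\leq A$.

\vip

{\it Step 1.} Let $X_t=\int u(t,x)\kappa_\ell(x)dx$. By (\ref{weak}) and (\ref{fb}), its
drift is at most $X_t/\ell^2+C(1+\tilde Y_\ell(u(t)))$. Define $\psi(x)=x$ for $x\leq0$
and $\psi(x)=\ell^2\arctan(x/\ell^2)$ for $x\geq0$. This function is $C^2$ and concave,
with $0\leq\psi'\leq1$, $x\psi'(x)\leq\ell^2$ and $-x^-\leq\psi(x)\leq x$. The It\^o
formula yields
\begin{equation}\label{ito}
\frac12\E\Big[\int_0^A|\psi''(X_t)|\,d\langle X\rangle_t\Big]
\leq\psi(X_0)-\E[\psi(X_A)]+CA\leq CA.
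\end{equation}

{\it Step 2.} Consider the set
$$
E_\ell=\{v\in\cX:\ Y_\ell(v)\geq\ell^2,\ Y_{2\ell}(v)<4\ell^2,\ \tilde Y_\ell(v)\leq\ell^2/2\},
$$
and suppose that $u(t)\in E_\ell$. Since $\kappa_\ell\leq2\kappa_{2\ell}$, we have
$X_t\in[\ell^2/2,8\ell^2]$, so $|\psi''(X_t)|\geq1/(C\ell^2)$. Since
$\kappa_\ell\leq\kappa_{2\ell}/8$ outside $[-8\ell,8\ell]$, this region contributes at
most $\ell^2/2$ to $Y_\ell(u(t))$. Hence $\int_{-8\ell}^{8\ell}u^+(t,x)dx\geq\ell^3/2$.
By $(\cC)$ and the Jensen inequality,
$$
\frac{d\langle X\rangle_t}{dt}\geq\frac{\e^2}{C\ell^2}\int_{-8\ell}^{8\ell}
(u^+(t,x))^{2\gamma}dx\geq\frac{\e^2}{C}\,\ell^{4\gamma-1}.
$$
Inserting these two bounds in (\ref{ito}), we get $\mu(E_\ell)\leq C_\e\ell^{3-4\gamma}$.

\vip

{\it Step 3.} We also have $\mu(\tilde Y_\ell>\ell^2/2)\leq2\pi\ell^{-2}$, so that
$$
\mu(Y_\ell\geq\ell^2)\leq\mu(Y_{2\ell}\geq(2\ell)^2)+C_\e\ell^{3-4\gamma}.
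$$
For fixed $A$, the mean of $Y_\ell$ under $\mu$ is finite and independent of $\ell$.
The left side thus tends to $0$ as $\ell\to\infty$. Summing over
$\ell,2\ell,4\ell,\dots$ and using $\gamma>3/4$, we find
$\mu(Y_\ell\geq\ell^2)\leq C_\e\ell^{3-4\gamma}$. This is enough, because
$|v|_{1/\ell}\leq\ell(Y_\ell(v)+\tilde Y_\ell(v))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Recall the reductions made in Section \ref{smax}. We may decrease $\eta$, so assume that
$\eta\leq\min(1,\delta_*)$ and $C\eta<\beta$, with $C$ as in (\ref{fb}). Fix a scale
$L_0\geq4/\eta$ beyond which all the previous results apply, and put $L_{n+1}=L_n^{100}$.
By Lemma \ref{base}, there is $\e_0>0$, depending only on $\eta$ and on the constants in
$(\cH)$ and $(\cC)$, such that $\delta_{L_0}\leq\eta/2$ for $\e\leq\e_0$. Fix
$\e\in(0,\e_0]$. By Proposition \ref{step} and induction,
$$
\delta_{L_n}+1/L_n\leq\eta/2+\sum_{i\leq n}1/L_i\leq\eta\quad\hbox{for all }n\geq0.
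$$

Let $\mu_n$ be the measure $\mu$ of Proposition \ref{tight} for $A=A_n=L_n^{17}$. It is
invariant under translations, and $\int(2-v(0))^+\mu_n(dv)\leq\eta$ by Proposition
\ref{flat}. The latter also shows that Proposition \ref{tight} applies. Hence for each
$\lambda>0$, the laws of $|v|_\lambda$ under the $\mu_n$ are tight. By Lemma \ref{smooth},
a subsequence of $\mu_nP_2$ converges weakly to a probability measure $Q_+$ on $\cX$.

The total variation distance between $\mu_nP_t$ and $\mu_n$ is at most $2t/A_n$. So along
this subsequence, $\mu_nP_t\to Q_+$ for every $t\geq0$. By the Feller property,
$Q_+P_t=Q_+$. Clearly $Q_+$ is homogeneous, and $\int(2-v(0))^+Q_+(dv)\leq\eta$ by lower
semicontinuity. This proves (i).

\vip

We turn to (ii). Proposition \ref{tight} passes to the limit and gives
$Q_+(|v|_1>2\ell^3)\leq C_\e\ell^{3-4\gamma}$. By invariance and (\ref{sm}), for
$0<\theta<(4\gamma-3)/3$,
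$$
\int|v(0)|^\theta Q_+(dv)\leq C\int(1+|v|_1)^\theta Q_+(dv)<\infty.
$$
Suppose finally that $\int|v(0)|Q_+(dv)<\infty$. Take expectations in the mild equation for
a fixed $u_0$, then integrate against $Q_+(du_0)$. By homogeneity the flux term vanishes,
and by invariance we are left with $\int b(v(0))Q_+(dv)=0$. But (\ref{fb}) shows that this
integral is at least $\beta-C\eta>0$, a contradiction.
\end{proof}

\section{Toward the equation without flux?}\label{sopen}

Theorem \ref{main} shows that locality, the comparison principle and ellipticity do not
imply uniqueness on the line. It does not settle the case $f=0$. The condition $c_+\ne c_-$
is essential in Lemma \ref{bounds}-(iii) and Lemma \ref{base}: it allows a bump to clean an
interval of length $L$ in a time close to $L$, while diffusion alone would need a time $L^2$.
We do not know whether $(\cH)$, $f=0$ and $\inf\sigma>0$ imply uniqueness.

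\vip

Our phases also rely on heavy tails, as point (ii) shows. The proof says nothing about
bounded $\sigma$, or about drifts such as $r-r^3$, which destroy high bumps quickly.

\vip

Finally, the exponent $0.77$ is an artifact of the crude estimate in Lemma \ref{heat}.
Heuristically, a droplet of age $t$ has mass at most of order $t^2$, while the heaviest
bump it has met has mass $t^{(3-2\gamma)/(2\gamma-1)}$. This suggests coexistence for
$\sigma(r)$ of order $(1+|r|)^\gamma$ and all $\gamma\in(3/4,5/6)$, but we have not proved it.

\section{Appendix}

The first lemma bounds the potentials of Section \ref{smax}.

\begin{lem}\label{pot}
Let $p>8$ and $\tau>0$. Assume that $\|F\|_p\leq\bar F$, $\|B\|_p\leq\bar B$ and
$\|S\|_p\leq\bar S$ at every point of $[t_0,t_0+\tau]\times\rr$. Then for all $x_0$, the
$c$-potential $Z$ satisfies
\begin{multline*}
\big\|\sup\{|Z(t,x)|:\ t_0\leq t\leq t_0+\tau,\ |x+c(t-t_0)-x_0|\leq\sqrt\tau\}\big\|_p\\
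\leq C_p(\bar F\tau^{1/2}+\bar B\tau+\bar S\tau^{1/4}).
\end{multline*}
\end{lem}

\begin{proof}
A change of frame reduces to $c=0$ and $t_0=x_0=0$, and parabolic scaling reduces to
$\tau=1$. The Burkholder and Minkowski inequalities, with the usual bounds on the increments
of $G$ in $L^2$ and of $G,G'$ in $L^1$, then give
$$
\|Z(t,x)-Z(s,y)\|_p\leq C_p(\bar F+\bar B+\bar S)(|t-s|^{1/4}+|x-y|^{1/2})
$$
on $[0,1]\times[-1,1]$. Since $Z(0,\cdot)=0$, the Kolmogorov criterion concludes.
\end{proof}

The second one is a smoothing property from weighted $L^1$ spaces.

\begin{lem}\label{smooth}
Assume $(\cH)$. For $p\geq2$, $\lambda>0$ and $0<t\leq\tau$, any mild solution satisfies
\begin{equation}\label{sm}
\|u(t,x)\|_p\leq C_{p,\lambda,\tau}\,e^{\lambda|x|}(1+t^{-1/2}|u_0|_\lambda).
\end{equation}
If $(\mu_n)$ are probability measures on $\cX$ under which the laws of $|v|_\lambda$ are tight
for each $\lambda>0$, then $(\mu_nP_2)$ is tight on $\cX$. Finally, $(P_t)$ is Feller.
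\end{lem}

\begin{proof}
Here constants may depend on $p,\lambda,\tau$. Set $g(x)=e^{-\lambda|x|}|u_0(x)|$ and
$q(t,x)=e^{-2\lambda|x|}(1+\|u(t,x)\|_p^2)$, which is bounded on $[0,\tau]\times\rr$. We have
$$
e^{\lambda|x|}G_t(x)\leq CG_{2t}(x),\qquad
e^{2\lambda|x|}(G_t^2+|G_t'|+G_t)(x)\leq Ct^{-1/2}G_{2t}(x),
$$
and $(G_{2t}*g)^2\leq Ct^{-1/2}|u_0|_\lambda\,G_{2t}*g$. The mild equation, with the
Burkholder, Minkowski and Cauchy--Schwarz inequalities, thus gives
$$
q(t)\leq C+Ct^{-1/2}|u_0|_\lambda\,G_{2t}*g+C\int_0^t(t-s)^{-1/2}G_{2(t-s)}*q(s)\,ds.
$$
Iterating and using the semigroup property, we get
$q(t)\leq C+Ct^{-1/2}|u_0|_\lambda\,G_{2t}*g$, whence (\ref{sm}).

Writing the mild equation from time $1$ and using (\ref{sm}) on $[1,2]$, we find
$$
\|u(2,x)-u(2,y)\|_p\leq Ce^{\lambda|x|}(1+|u_0|_\lambda)|x-y|^{1/2}\quad\hbox{for }|x-y|\leq1.
$$
The Kolmogorov criterion then shows that
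$$
\E\Big[\sup_{i\in\mathbb Z}e^{-2\lambda|i|}\|u(2)\|_{C^{1/4}([i,i+1])}\Big]
\leq C(1+|u_0|_\lambda).
$$
A subset of $\cX$ on which this weighted H\"older norm is bounded for each
$\lambda=1,1/2,1/3,\dots$ is relatively compact. The tightness claim follows.

The same computations apply to the difference of two solutions $u,v$, without the constant
terms and at any time $t>0$. They give
$\E[\sup_xe^{-2\lambda|x|}|u(t,x)-v(t,x)|]\leq C_t|u_0-v_0|_\lambda$, which implies the Feller
property.
\end{proof}

\end{document}
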